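\documentclass[oneside,11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{lmodern}
\usepackage[left=3cm,right=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\hO}{\widehat{\Omega}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ord}{\operatorname{ord}}

\title[Sharp Arakelov inequalities]
{Sharp Arakelov Inequalities over Higher-Dimensional Bases}
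\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove Arakelov inequalities with optimal constants over bases of arbitrary dimension. Let $f:X\to Y$ be a family of $n$-dimensional projective manifolds that is smooth outside a normal crossing divisor $D$ and semistable in codimension one. If $K_Y+D$ is pseudoeffective, then so is $\frac{mnr}{2}(K_Y+D)-c_1(\cW)$ for every rank $r$ subsheaf $\cW\subset f_*\omega_{X/Y}^m$. The constant is the one found by Viehweg and Zuo over curves, and it cannot be lowered in any dimension. We also prove the corresponding bound for every step of the Hodge filtration of a variation of Hodge structure of arbitrary weight. For the log canonical polarization, the factor $1/2$ improves to $1/(\dim Y+1)$. Over a compact canonically polarized base, nontrivial equality in the Hodge theoretic bound occurs only on ball quotients.
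\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Let $Y$ be a smooth complex projective variety of dimension $d$, and let $D$ be a reduced simple normal crossing divisor on $Y$. By a \emph{family over $(Y,D)$} we mean a surjective morphism $f:X\to Y$ from a smooth projective variety, with connected fibers, such that $f$ is smooth over $Y\setminus D$ and $\Delta=(f^*D)_{\mathrm{red}}$ has simple normal crossings. We write $n\geq1$ for its relative dimension and set
\[
 \omega_f=\omega_X(\Delta)\otimes f^*\omega_Y(D)^{-1}.
\]
This is $\omega_{X/Y}$ wherever $f^*D$ is reduced. If $d=1$, $f$ is semistable and $\deg(K_Y+D)\geq0$, the Arakelov inequality states that
\begin{align}\label{eq:curve}
 \frac{\deg\cW}{\rk\cW}\leq\frac{mn}{2}\deg(K_Y+D)
 \qquad\text{for every }0\neq\cW\subset f_*\omega_{X/Y}^m.
\end{align}
The problem of extending Arakelov inequalities to bases of dimension $d\geq2$ was raised by Viehweg \cite{Vie09}. In its sharp form, it consists of two questions:
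\begin{enumerate}
\item Does \eqref{eq:curve} extend to higher-dimensional bases with the same constant?
\item What is the optimal inequality for variations of Hodge structure of arbitrary weight over such bases?
\end{enumerate}

Over curves, the subject goes back to Arakelov \cite{Ara71}, Faltings \cite{Fal83} and Deligne \cite{Del87}. Higher weights are treated by Peters \cite{Pet00}, by Jost and Zuo \cite{JZ02}, and by Biquard, Collier, Garc\'ia-Prada and Toledo \cite{BCGT23}, while \eqref{eq:curve} is due to Viehweg and Zuo \cite{VZ06} and to M\"oller, Viehweg and Zuo \cite{MVZ06}. For $d\geq2$, Viehweg and Zuo obtained an optimal inequality in weight one with respect to the log canonical polarization \cite{VZ07}. Kov\'acs and Taji answered the qualitative form of Viehweg's question for canonically polarized fibers, with a constant that depends on the Hilbert polynomial \cite{KT24}; see also Shentu and Zhao \cite{SZ23}. In arbitrary weight, Brunebarbe bounded the Griffiths line bundle by an explicit multiple of $K_Y+D$ \cite{Bru20}. To our knowledge, the optimal constants in (1) and (2) had not been determined.

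In this paper, we answer both questions. Assume from now on that $d\geq2$, and write $\Omega=\Omega_Y^1(\log D)$ and $T=\Omega^*$. Let $\alpha\in N_1(Y)_{\mathbb{R}}$ be a movable class, that is, a class with nonnegative degree on every effective divisor. Denote the associated degree and slope by $\deg_\alpha$ and $\mu_\alpha$. The number that replaces $\frac12\deg(K_Y+D)$ is
\begin{align}\label{eq:sigma}
 \sigma_\alpha=\sup_{\cG\subset\Omega}\frac{\deg_\alpha\cG}{\rk\cG+1},
\end{align}
where $\cG$ runs over all coherent subsheaves, including zero.

By a \emph{variation on $(Y,D)$} we mean a polarized complex variation of Hodge structure on $Y\setminus D$ with unipotent local monodromy. Its Hodge filtration extends to subbundles $F^p$ of Deligne's canonical extension \cite{Sch73,Den23}. The graded bundle $E=\bigoplus E^p$ carries a Higgs field $\theta:E^p\to E^{p-1}\otimes\Omega$. For a general point $y\in Y$ and a general vector $v\in T_y$, let $\theta(v)$ be the contraction of $\theta$ with $v$, and set
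\[
 \rho_p=\sum_{i\geq p>j}\rk\bigl(\theta(v)^{i-j}:E^i_y\longrightarrow E^j_y\bigr).
\]
In terms of Hodge numbers, $\rho_p\leq\sum_{i\geq p>j}\min(\rk E^i,\rk E^j)$.

The main theorem reads as follows.

\begin{thm}\label{thm:main}
Let $\alpha$ be a movable class on $Y$.
\begin{itemize}
\item[(1)] For every family $f$ over $(Y,D)$, every $m\geq1$ and every nonzero subsheaf $\cW\subset f_*\omega_f^m$, one has
\[
 \mu_\alpha(\cW)\leq mn\,\sigma_\alpha.
\]
\item[(2)] For every variation on $(Y,D)$ and every $p$, one has
\[
 \deg_\alpha F^p\leq\rho_p\,\sigma_\alpha.
\]
\item[(3)] Suppose that $D=0$, that $K_Y$ is ample, and that $\alpha=K_Y^{d-1}$. If equality holds in \textup{(2)} for some $p$ with $\rho_p>0$, then $Y$ is a quotient of the complex unit ball.
\end{itemize}
\end{thm}

Part~(1) requires no positivity assumption on the fibers. Since $\omega_{X/Y}\subset\omega_f\otimes f^*\cO_Y(D)$, it also bounds the subsheaves of $f_*\omega_{X/Y}^m$, with an additional term $mD\cdot\alpha$ that is not needed when $f$ is semistable in codimension one. If $K_Y+D$ is pseudoeffective, then $\sigma_\alpha\leq\frac12(K_Y+D)\cdot\alpha$, so \eqref{eq:curve} holds against every movable class. If $K_Y+D$ is nef and big and $\alpha=(K_Y+D)^{d-1}$, then $\sigma_\alpha=(K_Y+D)^d/(d+1)$. These consequences, and the examples showing that they are sharp, are collected in Corollary~\ref{cor:sharp}.

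The difficulty is that the standard argument only uses the last nonzero iterate of the Higgs field on a subsheaf, together with the negativity of $\ker\theta$. This gives a bound in terms of the maximal slope of $\Omega$, which can be as large as $2\sigma_\alpha$. Over a curve, the missing factor is recovered by adding up the degrees along the Jordan strings of $\theta$. In higher dimension, Jordan strings exist only for the contracted field $\theta(v)$. They live on the projectivized tangent bundle $\mathbb{P}(T)$ and are usually not invariant under $\theta$, so the semistability of $E$ does not apply to them directly.

To control them, we use the integrability of $\theta$. The determinant of a $\theta(v)$-invariant subsheaf is a homogeneous polynomial $\zeta(v)$ with $\theta(v)\zeta(v)=0$. Hence $e^{\theta(x)}\zeta(v)$ is unchanged when $x$ moves along the affine line with direction $v$, and it is a polynomial in the Pl\"ucker coordinates of that line. This produces a Higgs morphism to a tensor power of Simpson's uniformizing Higgs bundle $\cO_Y\oplus\Omega$, whose Higgs subsheaves are bounded by $\sigma_\alpha$. Pluricanonical forms are treated by applying the same exponential to the cyclic cover of Viehweg and Zuo \cite{VZ02}.

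\begin{rem}\label{rem:history}
Subsheaves on $\mathbb{P}(T)$ that are invariant under the contracted field were used by Koziarz and Maubon for compact ball quotients \cite{KM17}. They bound the degrees of these subsheaves by integrating against the invariant transverse measure of the foliation by complex geodesics. Proposition~\ref{prop:invariant} is an algebraic counterpart of their result for an arbitrary pair $(Y,D)$, where no such foliation is available. The passage from $1/2$ to $1/(d+1)$ also appears in Royden's Schwarz lemma \cite{Roy80} and in \cite{KM10}.

For the log canonical polarization, we show that the factor $1/(d+1)$ is attained by variations of every weight. We do not know whether it is attained by families when $d\geq2$.
\end{rem}

Here is the plan of the paper. In Section~\ref{sec:uniformizing}, we estimate $\sigma_\alpha$ and bound the Higgs subsheaves of the tensor powers of $\cO_Y\oplus\Omega$. In Section~\ref{sec:contracted}, we apply this bound to invariant subsheaves on $\mathbb{P}(T)$ and to roots of pluricanonical forms. Section~\ref{sec:proof} contains the proof of Theorem~\ref{thm:main} and the examples.

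\section{The uniformizing Higgs bundle}\label{sec:uniformizing}

In this section, we fix a movable class $\alpha$. We use two results of \cite[Sections~2 and~4]{GKP16}: torsion-free sheaves have Harder--Narasimhan filtrations with respect to $\alpha$, and reflexive tensor products of $\alpha$-semistable sheaves are $\alpha$-semistable. A \emph{Higgs subsheaf} is a coherent subsheaf whose generic fiber is preserved by all contractions of the Higgs field.

Let $w_1\geq\cdots\geq w_d$ be the slopes of the Harder--Narasimhan quotients of $\Omega$, each repeated according to the rank. Then
\begin{align}\label{eq:subsets}
 \sum_{i\in S}w_i\leq(|S|+1)\,\sigma_\alpha
 \qquad\text{for every }S\subset\{1,\dots,d\}.
\end{align}
Indeed, it suffices to take $S=\{1,\dots,k\}$. If $k$ is the rank of a step of the filtration, this follows from \eqref{eq:sigma}, and both sides are affine in $k$ between two consecutive steps.

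\begin{lem}\label{lem:sigma}
If $K_Y+D$ is pseudoeffective, then $\sigma_\alpha\leq\frac12(K_Y+D)\cdot\alpha$. If $K_Y+D$ is nef and big and $\alpha=(K_Y+D)^{d-1}$, then $\Omega$ is $\alpha$-semistable and $\sigma_\alpha=(K_Y+D)^d/(d+1)$.
\end{lem}

\begin{proof}
In the first case, every torsion-free quotient of $\Omega$ has nonnegative degree on every movable class by Campana and P\u{a}un \cite{CP19}. Thus $\deg_\alpha\cG\leq(K_Y+D)\cdot\alpha$ for all $\cG\subset\Omega$, and the right-hand side is nonnegative. In the second case, semistability is a special case of the theorem of Guenancia and Taji on minimal log canonical pairs \cite{GT22}. A subsheaf of rank $k$ therefore contributes at most $\frac{k}{d(k+1)}(K_Y+D)^d$ to \eqref{eq:sigma}, and the supremum is attained by $\Omega$.
\end{proof}

Set $\hO=\cO_Y\oplus\Omega$, and regard its sections as linear functions of $\mathbf{x}=(x_0,x)\in\cO_Y\oplus T$. For a local section $\nu$ of $T$, let $\partial_\nu$ be the derivative at $t=0$ along
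\begin{align}\label{eq:translation}
 (x_0,x)\longmapsto(x_0,\,x+tx_0\nu).
\end{align}
Thus $\partial_\nu x_0=0$ and $\partial_\nu\lambda=\lambda(\nu)x_0$ for $\lambda\in\Omega$. These operators define Simpson's uniformizing Higgs field on $\hO$ \cite[Section~9]{Sim88}, and they act on tensor powers by the Leibniz rule. The next lemma is an instance of the tensor product theorem for Higgs sheaves. We give a direct proof, which applies to movable classes and also describes the case of equality.

\begin{lem}\label{lem:tensor}
Every nonzero Higgs subsheaf $\cI\subset\hO^{\otimes N}$ satisfies $\mu_\alpha(\cI)\leq N\sigma_\alpha$.

Suppose moreover that $\Omega$ is $\alpha$-semistable of positive degree, and that $\cI$ lies in the subbundle $\cR\subset\hO^{\otimes N}$ defined by an irreducible $\mathrm{GL}_{d+1}$-subrepresentation. If $\mu_\alpha(\cI)=N\sigma_\alpha$, then $\rk\cI=\rk\cR$.
\end{lem}

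\begin{proof}
Over the function field of $Y$, choose a basis $e_1,\dots,e_d$ of $\Omega$ adapted to the Harder--Narasimhan filtration, and put $e_0=x_0$ and $w_0=0$. The generic fiber of $\hO^{\otimes N}$ is graded by the multidegree $c=(c_0,\dots,c_d)\in\mathbb{Z}^{d+1}$, where $c_i$ counts the factors $e_i$. We call $\sum c_iw_i$ the weight of $c$. The tensors of weight at least $w$ span a saturated subsheaf of $\hO^{\otimes N}$. Outside codimension two, the quotient of weight $w$ in this filtration is a direct sum of tensor products of semistable sheaves, so it is semistable of slope $w$.

Choose a total order on $\mathbb{Z}^{d+1}$ that is compatible with addition and refines the weight. Let $J$ be the span of the lowest homogeneous components of the elements of the generic fiber of $\cI$. Then $\dim J=\rk\cI$. If $b=(b_0,\dots,b_d)$ is the average multidegree of a homogeneous basis of $J$, the preceding filtration gives
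\[
 \mu_\alpha(\cI)\leq\sum_{i=1}^db_iw_i,
 \qquad b_i\geq0,\qquad\sum_{i=0}^db_i=N.
\]

For $1\leq i\leq d$, let $\partial_i$ be the contraction of the Higgs field that sends $e_i$ to $e_0$ and kills the other basis vectors. It is homogeneous for the multigrading, so it preserves $J$. It is the raising operator of an $\mathfrak{sl}_2$-triple whose semisimple element acts by $c_0-c_i$. Writing $J_k$ for the part of $J$ on which $c_0-c_i=k$, we conclude that $\partial_i^k:J_{-k}\to J_k$ is injective for all $k\geq0$. Hence $b_i\leq b_0$. Applying \eqref{eq:subsets} to $S_t=\{i\geq1\mid b_i>t\}$, we obtain
\[
 \sum_{i=1}^db_iw_i=\int_0^{b_0}\sum_{i\in S_t}w_i\,dt
 \leq\sigma_\alpha\int_0^{b_0}(|S_t|+1)\,dt=N\sigma_\alpha.
\]

If $\Omega$ is semistable of positive degree, then \eqref{eq:subsets} is strict for $|S|<d$. Equality therefore forces $b_i=b_0$ for every $i$, so all the maps $\partial_i^k:J_{-k}\to J_k$ are bijective. By the Lefschetz decomposition, $J$ is spanned by lowest weight vectors and their images under the powers of $\partial_i$, and hence it is an $\mathfrak{sl}_2$-submodule. These $d$ copies of $\mathfrak{sl}_2$ generate $\mathfrak{sl}_{d+1}$. The generic fiber of $\cR$ is multigraded and therefore contains $J$, and it equals $J$ by irreducibility.
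\end{proof}

The input from Hodge theory is the following standard statement.

\begin{lem}\label{lem:hodge}
Let $(E,\theta)$ be the Higgs bundle of a variation on $(Y,D)$. Then $c_1(E)$ is numerically trivial, and $-c_1(\cH)$ is pseudoeffective for every Higgs subsheaf $\cH\subset E$.
\end{lem}

\begin{proof}
The first assertion holds because the canonical extension has nilpotent residues. For the same reason, the formation of $E$ commutes with duals, exterior powers and pullbacks to curves meeting $Y\setminus D$. If $s=\rk\cH>0$, there is a nonzero morphism $\det\cH\to\Lambda^sE$, and its image is killed by the Higgs field since $\theta$ is nilpotent. Let $\gamma:C\to Y$ be the normalization of a general member of a covering family of curves. Then $\gamma^*\det\cH$ is a Higgs subsheaf of $\gamma^*\Lambda^sE$, which is polystable of degree zero by Simpson \cite{Sim90}. Hence $\deg\gamma^*\det\cH\leq0$. By \cite{BDPP13}, a divisor class with nonnegative degree on all covering families of curves is pseudoeffective.
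\end{proof}

\section{Geometry of contracted Higgs fields}\label{sec:contracted}

In this section, we define a degree function on $\mathbb{P}(T)$, show that it is nonpositive on the subsheaves preserved by the contracted Higgs field, and bound the line subsheaves of $f_*\omega_f^m$.

\subsection{The degree function}

Let $\pi:P=\mathbb{P}(T)\to Y$ be the bundle of lines in $T$, so that $\cO_P(-1)\subset\pi^*T$ and $\pi_*\cO_P(k)=\Sym^k\Omega$ for $k\geq0$. Put $\xi=c_1(\cO_P(1))$. Since $d\geq2$, one has $\mathrm{Pic}(P)=\pi^*\mathrm{Pic}(Y)\oplus\mathbb{Z}\xi$, and we define a linear form $\delta$ on $\mathrm{Pic}(P)_{\mathbb{Q}}$ by
\[
 \delta(\pi^*M+k\xi)=\deg_\alpha M+2k\sigma_\alpha.
\]
For a coherent sheaf $\cS$ on $P$, we write $\delta(\cS)=\delta(\det\cS)$.

\begin{lem}\label{lem:effective}
Every effective $\mathbb{Q}$-divisor $Z$ on $P$ satisfies $\delta(Z)\geq0$. If $D=0$, $K_Y$ is ample and $\alpha=K_Y^{d-1}$, then equality holds only for $Z=0$.
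\end{lem}

\begin{proof}
We may assume that $Z$ is integral, of class $\pi^*M+k\xi$. Then $k\geq0$, and $Z$ defines an injection $M^{-1}\to\Sym^k\Omega$, so $-\deg_\alpha M\leq kw_1$. Consequently, $\delta(Z)\geq k(2\sigma_\alpha-w_1)$, which is nonnegative by \eqref{eq:subsets}. Under the additional assumptions,
\[
 2\sigma_\alpha-w_1=\Bigl(\frac{2}{d+1}-\frac1d\Bigr)K_Y^d>0.
\]
Thus $\delta(Z)=0$ implies $k=0$. Then $Z$ is the pullback of an effective divisor of degree zero on $Y$, so it vanishes.
\end{proof}

\subsection{Invariant subsheaves}

Let $(E,\theta)$ be the Higgs bundle of a variation on $(Y,D)$. Contraction with the tautological line gives a morphism
\[
 \Theta:\pi^*E\longrightarrow\pi^*E\otimes\cO_P(1).
\]

\begin{prop}\label{prop:invariant}
Let $\cS\subset\pi^*E$ be a nonzero subsheaf with $\Theta(\cS)\subset\cS\otimes\cO_P(1)$, and write $\det\cS=\pi^*M\otimes\cO_P(-a)$. Then $a\geq0$ and $\delta(\cS)\leq0$.

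Suppose moreover that $D=0$, $K_Y$ is ample and $\alpha=K_Y^{d-1}$. If $a>0$ and $\delta(\cS)=0$, then $Y$ is a ball quotient.
\end{prop}

\begin{proof}
Let $H=\Lambda^{\rk\cS}E$, and denote its Higgs field again by $\theta$. The nonzero morphism $\det\cS\to\pi^*H$ shows that $a\geq0$. It corresponds to a homogeneous polynomial map $\zeta$ of degree $a$ from $T$ to $H\otimes M^{-1}$. Since $\Theta$ is nilpotent on $\cS$, it acts by zero on $\det\cS$, which means that
\begin{align}\label{eq:killed}
 \theta(v)\zeta(v)=0\qquad\text{for all }v\in T.
\end{align}

For a local section $\ell$ of $H^*\otimes M$, define a function of two vectors $\mathbf{x}=(x_0,x)$ and $\mathbf{z}=(z_0,z)$ in $\cO_Y\oplus T$ by
\[
 \Phi_\ell(\mathbf{x},\mathbf{z})
 =\bigl\langle\ell,\;e^{\theta(x/x_0)}\,\zeta(x_0z-z_0x)\bigr\rangle.
\]
The exponential is a finite sum, so $\Phi_\ell$ is regular where $x_0\neq0$. The difference $z/z_0-x/x_0$ is a multiple of $x_0z-z_0x$, and the contractions of $\theta$ commute with each other. By \eqref{eq:killed}, we may therefore replace $x/x_0$ by $z/z_0$ in the exponential. Thus $\Phi_\ell$ is also regular where $z_0\neq0$, and hence it is a polynomial.

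This polynomial is bihomogeneous of bidegree $(a,a)$ and invariant under $\mathbf{z}\mapsto\mathbf{z}+t\mathbf{x}$. The polynomials with these two properties form the subbundle
\[
 \cR_a\subset\Sym^a\hO\otimes\Sym^a\hO\subset\hO^{\otimes2a}
\]
associated to the irreducible representation of highest weight $(a,a,0,\dots,0)$. We obtain a morphism
\[
 \Phi:H^*\otimes M\longrightarrow\cR_a,
\]
which is nonzero because $\Phi_\ell((1,0),(0,v))=\langle\ell,\zeta(v)\rangle$.

Applying \eqref{eq:translation} to both variables fixes $x_0z-z_0x$ and translates $x/x_0$ by $t\nu$. Hence $\partial_\nu\Phi_\ell=\Phi_{\ell\circ\theta(\nu)}$. It follows that $\cI=\mathrm{Im}\,\Phi$ is a Higgs subsheaf of $\hO^{\otimes2a}$ and that $\ker\Phi\otimes M^{-1}$ is a Higgs subsheaf of $H^*$. Lemma~\ref{lem:hodge} gives $\deg_\alpha(\cI\otimes M^{-1})\geq0$, and Lemma~\ref{lem:tensor} then yields
\begin{align}\label{eq:chain}
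 \deg_\alpha M\leq\mu_\alpha(\cI)\leq2a\sigma_\alpha.
\end{align}
This is the inequality $\delta(\cS)\leq0$.

Under the additional assumptions, both inequalities in \eqref{eq:chain} are equalities. By Lemma~\ref{lem:tensor}, $\cI$ and $\cR_a$ have the same rank. They also have the same slope $2a\sigma_\alpha$, so they agree outside codimension two. On the other hand, $\cI\otimes M^{-1}$ is a torsion-free Higgs quotient of degree zero of the polystable Higgs bundle $H^*$. It is therefore a direct summand and corresponds to a local system \cite[Section~1]{Sim92}. In particular, it is locally free with vanishing rational Chern classes.

Thus $\cI=\cR_a$, and the discriminant of $\cR_a$ vanishes. Since $a>0$ and $d\geq2$, the representation defining $\cR_a$ is nontrivial on $\mathrm{SL}_{d+1}$. Its discriminant is consequently a positive multiple of the discriminant $2(d+1)c_2(Y)-d\,c_1(Y)^2$ of $\hO$. Equality therefore holds in the Miyaoka--Yau inequality, and $Y$ is a ball quotient by Yau's theorem \cite{Yau77}.
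\end{proof}

\subsection{Roots of pluricanonical forms}

We call an open subset of $Y$ \emph{big} if its complement has codimension at least two. Let $f:X\to Y$ be a family over $(Y,D)$. Over a big open subset $Y^\circ$, there is an exact sequence of vector bundles
\begin{align}\label{eq:relative}
 0\longrightarrow f^*\Omega\longrightarrow\Omega_X^1(\log\Delta)
 \longrightarrow\Omega_f^1\longrightarrow0,
\end{align}
and $\Omega_f^n=\omega_f$, where $\Omega_f^q=\Lambda^q\Omega_f^1$. To see this, remove the singular locus of $D$, the images of the strata of $\Delta$ that dominate no component of $D$, and the critical values of the maps from the other strata to $D$. Let $y_1,\dots,y_d$ be local coordinates with $D=(y_1=0)$. At a point of $\Delta$, the form $f^*d\log y_1$ has a nonzero residue, while $f^*dy_2,\dots,f^*dy_d$ restrict to independent forms on the stratum through that point. Hence the first map in \eqref{eq:relative} is injective on fibers.

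The cyclic cover and the comparison morphism in the next proof are those of Viehweg and Zuo \cite{VZ02}. We include the construction because we need to bound the entire Higgs subsheaf generated by the root of a pluricanonical form.

\begin{prop}\label{prop:line}
Let $B$ be a divisor on $Y$. If there is a nonzero morphism $\cO_Y(B)\to f_*\omega_f^m$ over a big open subset of $Y$, then $B\cdot\alpha\leq mn\,\sigma_\alpha$.
\end{prop}

\begin{proof}
We may assume that the morphism is defined on $Y^\circ$. It corresponds to a nonzero rational section $s$ of $\omega_f^m$ with $\mathrm{div}(s)\geq f^*B$ over $Y^\circ$. The first two steps of the filtration that \eqref{eq:relative} induces on $\Omega_X^{n-q}(\log\Delta)$ give extensions
\begin{align}\label{eq:koszul}
 0\longrightarrow\Omega_f^{n-q-1}\otimes f^*\Omega
 \longrightarrow\mathcal{K}^{n-q}\longrightarrow\Omega_f^{n-q}\longrightarrow0.
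\end{align}
On $Y^\circ$, set $G^q=R^qf_*(\Omega_f^{n-q}\otimes\omega_f^{-1})$, so that $G^0=\cO_{Y^\circ}$. Let $\tau:G^q\to G^{q+1}\otimes\Omega$ be the connecting morphism of \eqref{eq:koszul} tensored with $\omega_f^{-1}$.

Choose a dense open subset $V\subset Y^\circ$ disjoint from $D$ and from the support of $B$. Let $\psi:W\to f^{-1}(V)$ be a projective resolution of an irreducible component of the cyclic cover defined by $s$. It carries a section $t$ of $\psi^*\omega_f$ with $t^m=\psi^*s$. After shrinking $V$, the morphism $h=f\circ\psi:W\to V$ is smooth. The Higgs bundle of $R^nh_*\mathbb{C}$ is
\[
 E=\bigoplus_qR^qh_*\Omega_{W/V}^{n-q},
\]
and its Higgs field $\theta$ is the connecting morphism of the analogue of \eqref{eq:koszul} for $h$ \cite[Section~1.4]{Kat72}. Multiplication by $t$, followed by the pullback of forms, maps the twisted sequences for $f$ to the sequences for $h$. It therefore induces a morphism $\beta:\bigoplus G^q|_V\to E$ that intertwines $\tau$ and $\theta$. The relative $n$-form $\eta=\beta(1)$ is nonzero since $\psi$ is generically \'etale, and
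\begin{align}\label{eq:factorization}
 \theta(v_1)\cdots\theta(v_q)\,\eta
 =\beta\bigl(\tau(v_1)\cdots\tau(v_q)\,1\bigr)
\end{align}
for local sections $v_1,\dots,v_q$ of $T$.

Any product of $n+1$ contractions of $\theta$ vanishes. Hence the formula
\[
 \Phi_\ell(\mathbf{x})=x_0^n\bigl\langle\ell,\;e^{\theta(x/x_0)}\eta\bigr\rangle
\]
defines a nonzero morphism $\Phi:E^*\to\Sym^n\hO|_V$, which again satisfies $\partial_\nu\Phi_\ell=\Phi_{\ell\circ\theta(\nu)}$. Let $\cI\subset\Sym^n\hO$ be the saturated subsheaf on $Y$ with the same generic fiber as $\mathrm{Im}\,\Phi$. It is a Higgs subsheaf, and we denote its rank by $k$. We claim that
\begin{align}\label{eq:claim}
 c_1(\cI)-\frac kmB\quad\text{is pseudoeffective}.
\end{align}
Together with Lemma~\ref{lem:tensor}, this gives $\frac1mB\cdot\alpha\leq\mu_\alpha(\cI)\leq n\sigma_\alpha$, as required.

Take a connected finite \'etale cover of $V$ on which the torsion-free quotient of $R^nh_*\mathbb{Z}$ is trivial modulo $3$. Extend it to a morphism $g:Y'\to Y$, where $Y'$ is smooth and projective and $D'=Y'\setminus g^{-1}(V)$ is a simple normal crossing divisor. The local monodromies along $D'$ are quasi-unipotent and congruent to the identity modulo $3$, so they are unipotent. Let $E'$ be the Higgs bundle of the resulting variation on $(Y',D')$. Let $\cH\subset E'$ be the saturated Higgs subsheaf generated by $g^*\eta$ at the generic point. The transpose of $\Phi$ identifies the generic fibers of $g^*\cI^*$ and $\cH$. Its determinant is a rational section of $\det\cH\otimes g^*\det\cI$, whose divisor we denote by $R$.

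Let $\Gamma\subset Y'$ be a prime divisor such that $g(\Gamma)$ is a divisor, and let $v_1,\dots,v_q$ be sections of $T$ near the generic point of $g(\Gamma)$. We show that, as a rational section of $E'$,
\begin{align}\label{eq:order}
 \ord_\Gamma\,g^*\bigl(\theta(v_1)\cdots\theta(v_q)\eta\bigr)
 \geq\frac1m\ord_\Gamma(g^*B).
\end{align}
This is clear unless $\Gamma\subset D'$. In that case, it can be checked on a smooth affine curve $C$ that meets $\Gamma$ transversally at a general point $c$ and otherwise lies over $V$. Let $\gamma:C\to Y^\circ$ be the induced morphism. We may replace $C$ by a cover ramified at $c$, since this multiplies both sides by the ramification index. We may thus assume that $b=\ord_c(\gamma^*B)$ is divisible by $m$. By semistable reduction \cite{KKMS73}, we may also assume that $W\times_V(C\setminus\{c\})$ has a projective semistable model $h_C:W_C\to C$ on which $\psi$ extends to $\psi_C:W_C\to X$. Let $\Omega_{h_C}^{n-q}$ be the bundle of relative logarithmic forms of this model. By Steenbrink's theorem \cite{Ste76}, the pullback of $E'$ to $C$ is $\bigoplus_qR^qh_{C*}\Omega_{h_C}^{n-q}$.

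Let $z$ be a local parameter at $c$. The $m$th power of $z^{-b/m}t$ is $z^{-b}\psi_C^*s$, which is regular near the central fiber. Since $W_C$ is normal, $z^{-b/m}t$ is itself a regular section of $\psi_C^*\omega_f$ there. Moreover, $\psi_C^{-1}(\Delta)$ lies in the central fiber, so logarithmic forms pull back to logarithmic forms. Multiplication by $z^{-b/m}t$ therefore gives morphisms
\[
 \psi_C^*(\Omega_f^{n-q}\otimes\omega_f^{-1})\longrightarrow\Omega_{h_C}^{n-q},
 \qquad
 \gamma^*G^q\longrightarrow R^qh_{C*}\Omega_{h_C}^{n-q}
\]
near $c$, and the second one extends $z^{-b/m}\gamma^*\beta$. The section $\tau(v_1)\cdots\tau(v_q)1$ of $G^q$ is regular at $\gamma(c)$, so \eqref{eq:factorization} proves \eqref{eq:order}.

At the generic point of $g(\Gamma)$, the sheaf $\cI^*$ is a free quotient of $\bigoplus_{q\leq n}\Sym^qT$. It is thus generated by the monomials $v_1\cdots v_q$, which the transpose of $\Phi$ sends to constant multiples of the sections in \eqref{eq:order}. Since $\cH$ is saturated, we obtain $\ord_\Gamma R\geq\frac km\ord_\Gamma(g^*B)$. The remaining prime divisors of $Y'$ are contracted by $g$, so $g_*R\geq\frac km\deg(g)B$. Finally,
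\[
 \deg(g)\,c_1(\cI)=g_*R-g_*c_1(\cH),
\]
and $-c_1(\cH)$ is pseudoeffective by Lemma~\ref{lem:hodge}. This proves \eqref{eq:claim}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We begin by expressing the class of $F^p$ in terms of invariant subsheaves on $P$.

\begin{lem}\label{lem:strings}
For every variation on $(Y,D)$ and every $p$, there are nonzero $\Theta$-invariant subsheaves $\cS_1,\dots,\cS_e\subset\pi^*E$, rational numbers $\epsilon_s\geq0$, and an effective $\mathbb{Q}$-divisor $Z$ on $P$ such that
\begin{align}\label{eq:strings}
 \pi^*c_1(F^p)=\frac{\rho_p}{2}\,\xi+\sum_{s=1}^e\epsilon_s\,c_1(\cS_s)-Z.
\end{align}
\end{lem}

\begin{proof}
Trivialize $\cO_P(1)$ at the generic point of $P$. There $\Theta$ is an endomorphism of degree $-1$ of a graded vector space, so it has a homogeneous Jordan basis. Suppose that the $s$th Jordan string consists of $l_s$ vectors, of which $u_s$ have degree at least $p$. The rank of $\Theta^{i-j}:\pi^*E^i\to\pi^*E^j$ at the generic point is the number of strings that meet both degrees. Hence
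\[
 \rho_p=\sum_su_s(l_s-u_s).
\]
Number the strings so that the ratios $t_s=u_s/l_s$ satisfy $t_1\geq\cdots\geq t_e$, and put $t_{e+1}=0$. Let $\cS_s\subset\pi^*E$ be the saturated subsheaf spanned by the first $s$ strings, with $\cS_0=0$. It is graded and $\Theta$-invariant.

Fix $s$, and abbreviate $l=l_s$ and $u=u_s$. The quotient $\cS_s/\cS_{s-1}$ is a direct sum of torsion-free sheaves $\cL_1,\dots,\cL_l$ of rank one, listed by decreasing Hodge degree. The morphisms $\cL_i\to\cL_{i+1}\otimes\cO_P(1)$ induced by $\Theta$ are nonzero. Thus $(j-i)\xi-c_1(\cL_i)+c_1(\cL_j)$ is effective for $i<j$. Since $\sum_{i\leq u<j}(j-i)=u(l-u)l/2$, we get
\[
 \sum_{i\leq u}c_1(\cL_i)-t_s\,c_1(\cS_s/\cS_{s-1})
 =\frac1l\sum_{i\leq u<j}\bigl(c_1(\cL_i)-c_1(\cL_j)\bigr)
 =\frac{u(l-u)}{2}\,\xi-Z_s
\]
for an effective $\mathbb{Q}$-divisor $Z_s$. As $s$ varies, the first terms add up to $\pi^*c_1(F^p)$. Summation by parts now gives \eqref{eq:strings}, with $\epsilon_s=t_s-t_{s+1}$ and $Z=\sum Z_s$.
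\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For part~(1), we use Viehweg's fiber product trick. Let $r=\rk\cW$. Over $Y\setminus D$, the $r$th fiber power of $X$ is smooth and irreducible. A log resolution of its closure gives a family $f':X'\to Y$ over $(Y,D)$ of relative dimension $nr$, with projections $q_1,\dots,q_r:X'\to X$. Choose a big open subset of $Y$ over which $\cW$ is locally free and \eqref{eq:relative} holds for both families. There, pullback and exterior product of relative logarithmic forms define a morphism $\bigotimes_iq_i^*\omega_f\to\omega_{f'}$, which is an isomorphism over $Y\setminus D$. We obtain
\[
 \det\cW\longrightarrow\cW^{\otimes r}\longrightarrow
 (f_*\omega_f^m)^{\otimes r}\longrightarrow f'_*\omega_{f'}^m,
\]
and this composite is generically injective by the K\"unneth formula. Proposition~\ref{prop:line}, applied to $f'$, gives $\deg_\alpha\cW\leq mnr\,\sigma_\alpha$.

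For part~(2), apply $\delta$ to \eqref{eq:strings}. Since $\delta(\xi)=2\sigma_\alpha$, Proposition~\ref{prop:invariant} and Lemma~\ref{lem:effective} give
\[
 \deg_\alpha F^p=\rho_p\sigma_\alpha+\sum_s\epsilon_s\delta(\cS_s)-\delta(Z)
 \leq\rho_p\sigma_\alpha.
\]

In the situation of part~(3), equality implies that $Z=0$ and that $\delta(\cS_s)=0$ whenever $\epsilon_s>0$. Write $\det\cS_s=\pi^*M_s\otimes\cO_P(-a_s)$. Restricting \eqref{eq:strings} to a fiber of $\pi$ gives $\sum\epsilon_sa_s=\rho_p/2>0$. Thus some $\cS_s$ has $a_s>0$ and $\delta(\cS_s)=0$, and $Y$ is a ball quotient by Proposition~\ref{prop:invariant}.
\end{proof}

\begin{cor}\label{cor:sharp}
Let $\cW\subset f_*\omega_f^m$ have rank $r\geq1$, and consider a variation on $(Y,D)$ with $E=\bigoplus_{p=0}^kE^p$.
\begin{itemize}
\item[(1)] If $K_Y+D$ is pseudoeffective, then so are the classes
\begin{gather*}
 \frac{mnr}{2}(K_Y+D)-c_1(\cW),\qquad
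 \frac{\rho_p}{2}(K_Y+D)-c_1(F^p),\\
 \frac{k(k+2)\rk E}{12}(K_Y+D)-\sum_{p=1}^kc_1(F^p).
\end{gather*}
For any $d\geq2$ and $m,n,k\geq1$, the factors $1/2$ and $1/12$ cannot be decreased.
\item[(2)] If $K_Y+D$ is nef and big, then
\begin{align*}
 c_1(\cW)\cdot(K_Y+D)^{d-1}&\leq\frac{mnr}{d+1}(K_Y+D)^d,\\
 c_1(F^p)\cdot(K_Y+D)^{d-1}&\leq\frac{\rho_p}{d+1}(K_Y+D)^d.
\end{align*}
For any $d\geq2$ and $k\geq1$, there is a variation for which the last inequality is an equality with $p=k$ and $\rho_k=k$.
\end{itemize}
\end{cor}

\begin{proof}
The inequalities follow from Theorem~\ref{thm:main} and Lemma~\ref{lem:sigma}, since the movable cone is dual to the pseudoeffective cone. For the third class in~(1), note that a Jordan string of length $l\leq k+1$ contributes
\[
 \sum_{u=1}^{l-1}u(l-u)=\frac{l(l^2-1)}{6}\leq\frac{k(k+2)}{6}\,l
\]
to $\sum_p\rho_p$.

To see that (1) is sharp, let $Y_1$ be the compactified modular curve of level three, with cusps $D_1$. The Hodge bundle $\lambda$ of its semistable universal elliptic curve has positive degree and satisfies $\lambda^2\cong\omega_{Y_1}(D_1)$. Let $Y_2$ be any canonically polarized manifold of dimension $d-1$. Put $Y=Y_1\times Y_2$ and $D=D_1\times Y_2$, and let $\alpha$ be the class of $Y_1\times\{\mathrm{pt}\}$, so that $(K_Y+D)\cdot\alpha=2\deg\lambda$. As in the proof of Theorem~\ref{thm:main}, the $n$th fiber power of the universal curve gives a family over $(Y,D)$ for which $f_*\omega_f^m$ contains the pullback of $\lambda^{mn}$. The $k$th symmetric power of the weight one variation has rank $k+1$ and satisfies $\rho_p=p(k+1-p)$ and $\deg_\alpha F^p=\rho_p\deg\lambda$ for $1\leq p\leq k$. In these examples, all three classes have degree zero on $\alpha$.

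For (2), let $Y$ be the quotient of the ball by a torsion-free cocompact lattice in $\mathrm{SU}(d,1)$. Its uniformizing variation has Higgs bundle $L\oplus(L\otimes T_Y)$, where $(d+1)L$ is numerically equivalent to $K_Y$ and $\theta(v)$ is multiplication by $v$ \cite[Section~9]{Sim88}. The $k$th symmetric power of this variation has $F^k=L^k$ and $\rho_k=k$, so equality holds.
\end{proof}

\end{document}
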